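\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathpazo}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\cor}{\mathrm{cor}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\KL}[2]{\mathcal{D}_{\mathrm{KL}}\left(#1\,\|\,#2\right)}
\newcommand{\Dchi}[2]{\mathcal{D}_{\chi^2}\left(#1\,\|\,#2\right)}
\newcommand{\Hel}{\mathcal{H}^2}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
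\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}

\title{Optimal Mixing via Spectral Independence\\ for Multi-Spin Systems with Unbounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen and Feng (2024) used coupling independence to compare the relaxation time of the Glauber dynamics with its relaxation time on pinned subgraphs whose degree is smaller by a factor $\eta$. We prove that spectral independence is enough, and we reduce the loss in the comparison from $2^{O(M/\eta)}$ to $2(2/\eta)^{M-1}$, where $M$ is the independence constant. We then pass from variance to entropy. If every edge has effective strength $O(1/\Delta)$, where $\Delta$ is the maximum degree and hard constraints are allowed, then spectral independence implies approximate tensorization of entropy and $O(n\log n)$ mixing. The constants depend neither on $\Delta$ nor on the number of spins. Combined with known spectral estimates, this gives the optimal $O(n\log n)$ mixing time for:
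\begin{itemize}
\item $q$-colorings of arbitrary graphs with $q\ge(1+1/\e+\delta)\Delta$ and $\Delta\geq\Delta_0(\delta)$, where the best degree-free bound was $O(n^2\log q)$, due to Yang (2026);
\item list-colorings of triangle-free graphs with $\Delta\ge3$ and lists of size at least $(\alpha^\star+\delta)\Delta$, where $\alpha^\star\approx1.763$;
\item the hardcore model on balanced bipartite graphs with $\lambda\le(1-\delta)\lambda_c(\Delta_L)$, from every initial state.
\end{itemize}
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{spin system} describes random variables that interact along the edges of a graph $G=(V,E)$. Throughout, $n=|V|$, and $\Delta\ge2$ is an integer upper bound on the degrees of $G$. A vertex $v$ carries a finite set of spins $L_v$ and a positive probability vector $\pi_v$ on $L_v$, its \emph{external field}. An edge $uv$ carries an \emph{interaction} $A_{uv}:L_u\times L_v\to[0,1]$, with $A_{uv}(a,c)=A_{vu}(c,a)$. These normalizations lose no generality. The \emph{Gibbs distribution} is
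\[
\mu(\sigma)\propto\prod_{v\in V}\pi_v(\sigma_v)\prod_{uv\in E}A_{uv}(\sigma_u,\sigma_v).
\]
Proper colorings, the hardcore model, and the Ising and Potts models are all of this form.

The simplest sampler for $\mu$ is the \emph{Glauber dynamics}. Its state is a configuration $X$ in the support $\Omega(\mu)$. One step chooses a uniform vertex $v$ and redraws $X_v$ from $\mu_v(\cdot\mid X_{V\setminus v})$. The \emph{mixing time} $\Tmix(\mu,\eps)$ is the number of steps after which the chain is within total variation distance $\eps$ of $\mu$ from every initial state. The \emph{relaxation time} $\Trel(\mu)$ is the inverse of its spectral gap. The best orders one can expect are $n\log n$~\cite{HS07} and $n$, respectively. The generic conversion from relaxation time to mixing time costs a factor $\log(1/\min_{\sigma\in\Omega(\mu)}\mu(\sigma))$, so even an optimal relaxation time typically gives only quadratic mixing.

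\emph{Spectral independence}~\cite{ALO20,CGSV21,FGYZ21} is a standard route to both bounds. Chen, Liu and Vigoda~\cite{CLV21} showed that it gives optimal mixing when degrees are bounded above and marginals are bounded below. For unbounded degree, the general spectral gap bound of Jain, Pham and Vuong~\cite{JPV22} loses a factor polynomial in $\Delta$. Optimal bounds for $2$-spin systems were obtained in~\cite{CFYZ21,AJKPV22,CE22,CFYZ22} by methods designed for Boolean variables. For multi-spin systems, Chen and Feng~\cite{CF24} obtained optimal relaxation times from the stronger hypothesis of \emph{coupling independence}. Their near-linear mixing bound needs a monotone system and an extremal initial state, so it does not cover colorings. Recent Bochner-type arguments~\cite{CL26,LO26,Yan26} have greatly enlarged the range in which colorings have an optimal spectral gap. For unbounded degree they also give quadratic mixing times. This leaves the following question.

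\begin{center}\itshape
Does spectral independence give optimal relaxation and mixing times\\
for multi-spin systems, uniformly in the degree and in the number of spins?
\end{center}

We prove two general results in answer.
\begin{itemize}
\item \textbf{Relaxation time comparison.} The main comparison theorem of~\cite{CF24} holds under spectral independence alone, with a smaller loss and a weaker requirement on the degree (Theorem~\ref{thm:rel}).
\item \textbf{Optimal mixing.} Under a one-vertex condition that we call \emph{tameness}, spectral independence implies approximate tensorization of entropy and $O(n\log n)$ mixing from every initial state (Theorem~\ref{thm:mix}). The coloring and hardcore models treated in~\cite{CF24} are tame.
\end{itemize}

\paragraph{Organization of the paper}
Section~\ref{sec:apps} lists the applications. Section~\ref{sec:results} states the general theorems and outlines their proofs, and Section~\ref{sec:prelim} collects standard tools. The comparison theorem is proved in Section~\ref{sec:rel} and the mixing theorem in Sections~\ref{sec:mix} and~\ref{sec:EI}. The applications are derived in Sections~\ref{sec:hardcore} and~\ref{sec:coloring}.

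\subsection{Applications}\label{sec:apps}

Given color lists $(L_v)_{v\in V}$, let $\mu$ be uniform on the proper list-colorings of $G$. Ordinary $q$-colorings correspond to $L_v=[q]$.

\begin{theorem}[Coloring: General Graphs]\label{thm:general}
For every $\delta>0$ there is $\Delta_0(\delta)$ with the following property. If $G$ has maximum degree at most $\Delta$, where $\Delta\ge\Delta_0(\delta)$, and $q\ge(1+1/\e+\delta)\Delta$, then the Glauber dynamics on proper $q$-colorings of $G$ satisfies $\Tmix(\mu,\eps)=O_\delta(n\log\frac n\eps)$.
\end{theorem}

In this regime Yang~\cite{Yan26} proved $O_\delta(n)$ relaxation time. This gives $O_\delta(n^2\log q)$ mixing, and $O_{\delta,\Delta,q}(n\log n)$ mixing through~\cite{CLV21}. We use Yang's spectral estimate as an input; our contribution is the optimal mixing time with a constant free of $\Delta$ and $q$. On general graphs, such a bound for the Glauber dynamics was known for $q\ge(2+\delta)\Delta$~\cite{Jer95}, and to our knowledge not below $2\Delta$. For the flip dynamics it is known when $q\ge1.809\Delta$ and $\Delta\ge125$~\cite{CV25}. Degree-free $O(n\log n)$ bounds with fewer colors are available under girth assumptions~\cite{DFHV13,JMV26}.

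Let $\alpha^\star\approx1.763$ be the positive root of $\alpha=\e^{1/\alpha}$.

\begin{theorem}[Coloring: Triangle-Free Graphs]\label{thm:trianglefree}
Let $\delta>0$. If $G$ is triangle-free with maximum degree $\Delta\ge3$, and $|L_v|\ge(\alpha^\star+\delta)\Delta$ for all $v$, then $\Tmix(\mu,\eps)=O_\delta(n\log\frac n\eps)$.
\end{theorem}

Under the same hypothesis, \cite[Theorems 1 and 4]{CF24} give $O_\delta(n)$ relaxation time and a separate recursive sampler that makes $n(\log\frac n\eps)^{C(\delta)}$ updates. The entropy inequality behind Theorem~\ref{thm:trianglefree} implies the first result, and the Glauber dynamics itself now improves on the second.

Both theorems come from the next statement, which will also convert future spectral independence results with linear slack into optimal mixing.

\begin{proposition}\label{prop:coloring}
Let $\delta\in(0,1]$ and suppose $|L_v|\ge\deg(v)+\max\{2,\delta\Delta\}$ for all $v$. If $\mu$ is $M$-spectrally independent, then it satisfies $O_{\delta,M}(1)$-approximate tensorization of entropy, and $\Tmix(\mu,\eps)=O_{\delta,M}(n\log\frac n\eps)$.
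\end{proposition}

The hardcore model with fugacity $\lambda$ gives weight $\lambda^{|I|}$ to each independent set $I$. Let $G$ be bipartite, with maximum degrees $\Delta_L\ge3$ and $\Delta_R$ on its two sides. It is \emph{$\beta$-balanced} if $\Delta_R\le\beta\Delta_L$. Write $\lambda_c(d)=(d-1)^{d-1}/(d-2)^d$.

\begin{theorem}[Bipartite Hardcore: Mixing Time]\label{thm:hardcore}
Let $\delta\in(0,1)$ and $\beta>1$. If $G$ is $\beta$-balanced and $\lambda\le(1-\delta)\lambda_c(\Delta_L)$, then $\Tmix(\mu,\eps)=O_{\delta,\beta}(n\log\frac n\eps)$.
\end{theorem}

Chen, Liu and Yin~\cite{CLY23} proved polynomial mixing for this range of $\lambda$ on all bipartite graphs. For balanced graphs, \cite[Theorem 6]{CF24} gives $n(\log\frac n\eps)^{C(\delta,\beta)}$ steps, provided that the chain starts with the whole left side occupied.

\section{Technical Results and Proof Overview}\label{sec:results}

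\subsection{Spectral Independence}

We write $\mu_S$ for the marginal of $\mu$ on $S\subseteq V$ and $N(v)$ for the neighborhood of $v$. A \emph{pinning} with free set $S$ is an element $\tau\in\Omega(\mu_{V\setminus S})$, and $\mu^\tau$ is $\mu$ conditioned on $\tau$.

\begin{definition}[Spectral Independence]
Let $M\ge1$. A distribution $\mu$ is \emph{$M$-spectrally independent} if, for every pinning $\tau$ and all functions $g_v:L_v\to\mathbb R$,
\begin{equation}\label{eq:SI}
\Var_{\mu^\tau}\Big[\sum_v g_v(X_v)\Big]\le M\sum_v\Var_{\mu^\tau}[g_v(X_v)].
\end{equation}
\end{definition}

This is the variational form of the usual eigenvalue bound on the influence matrix. By contrast, \emph{$M$-coupling independence} asks for positive weights $\rho(v)$ such that, whenever two pinnings differ only at $v$, the two conditional distributions have a coupling $(X,Y)$ with $\E\sum_u\rho(u)\one[X_u\ne Y_u]\le M\rho(v)$. It implies $M$-spectral independence (Lemma~\ref{lem:toSI}). The converse fails quantitatively: the monomer-dimer model has a degree-free bound for spectral independence but not for coupling independence~\cite{CCZ26}.

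\subsection{Compare Markov Chains via Spectral Independence}

For $\eta\in(0,1]$, let $D(\eta)$ be the family of sets $S\subseteq V$ for which $G[S]$ has maximum degree at most $\eta\Delta$. Following~\cite{CF24}, put
\[
\Trel^{(\eta)}(\mu)=\max\{\Trel(\mu^\tau):\tau\text{ is a pinning with free set in }D(\eta)\}.
\]
Here the dynamics for $\mu^\tau$ still chooses its vertex among all $n$ vertices.

\begin{theorem}[Relaxation Time Comparison]\label{thm:rel}
Let $\mu$ be an $M$-spectrally independent Gibbs distribution and let $\eta\in(0,1]$. If $\eta\Delta\ge72M\log\Delta$, then
\[
\Trel(\mu)\le2\left(\frac2\eta\right)^{M-1}\Trel^{(\eta)}(\mu).
\]
\end{theorem}

\begin{remark}[Comparison with {\cite[Theorem 9]{CF24}}]
That theorem assumes $M$-coupling independence, $\eta\le1/(2\lceil M\rceil)$, and a degree of order at least $(M/\eta)^2\log(M/\eta)$. It loses a factor $2^{O(M/\eta)}$. Theorem~\ref{thm:rel} assumes only spectral independence, allows every $\eta$, and needs a degree of order $(M/\eta)\log(2M/\eta)$. For fixed $M$ its loss is polynomial in $1/\eta$. Spectral independence is moreover necessary for linear relaxation time under all pinnings~\cite{AJKPV24}.
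\end{remark}

\subsection{Optimal Mixing for Tame Systems}

For a vertex $u$, a set $T\subseteq N(u)$ and $x\in\prod_{w\in T}L_w$, define the \emph{local distribution}
\[
\pi_u^x(a)=\frac1{Z_u^x}\,\pi_u(a)\prod_{w\in T}A_{uw}(a,x_w),\qquad a\in L_u,
\]
whenever the normalizing constant $Z_u^x$ is positive.

\begin{definition}[Tameness]\label{def:tame}
Let $K\ge2$. A spin system is \emph{$K$-tame} if, for every local distribution $\pi_u^x$, every $v\in N(u)$ (possibly in $T$) and every $c\in L_v$,
\[
\E_{a\sim\pi_u^x}[A_{uv}(a,c)]\ge K^{-1/\Delta}.
\]
\end{definition}

Thus one more edge constraint removes only an $O(1/\Delta)$ fraction of the weight at a vertex. Since $K$ is an arbitrary constant, tameness does not force decay of correlations. For example, the hardcore model with $\lambda=100/\Delta$ is tame.

We say that $\mu$ satisfies \emph{$C$-approximate tensorization of entropy}~\cite{CMT15} if $\Ent_\mu[f]\le C\sum_v\mu[\Ent_v f]$ for all $f\ge0$. Here $\mu[\Ent_vf]$ is the expected entropy of $f$ conditional on $X_{V\setminus v}$. Approximate tensorization of variance is defined in the same way, and is equivalent to $\Trel(\mu)\le Cn$.

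\begin{theorem}[Optimal Mixing]\label{thm:mix}
Let $\mu$ be the Gibbs distribution of a $K$-tame spin system. If $\mu$ is $M$-spectrally independent, then $\mu$ and all $\mu^\tau$ satisfy $C$-approximate tensorization of entropy with
\[
C=\exp\left(O(K^4M^2\log(KM))\right).
\]
Moreover, $\Tmix(\mu,\eps)=O(Cn\log\frac{Kn}\eps)$. The implicit constants are absolute.
\end{theorem}

Tensorization of entropy implies tensorization of variance by linearization. With Lemma~\ref{lem:toSI}, it follows that three properties of a family of $K$-tame systems are equivalent: bounded spectral independence, linear relaxation time under all pinnings, and bounded tensorization of entropy under all pinnings.

\begin{remark}[Scope]
Theorem~\ref{thm:mix} needs some local hypothesis. The Ising model on one edge is $2$-spectrally independent at every temperature, yet it can mix arbitrarily slowly. The sampler and the monotone comparison in~\cite[Theorems 13 and 15]{CF24} do not assume tameness, so they are not special cases of Theorem~\ref{thm:mix}. Our applications improve mixing times; they do not lower the number of colors needed for polynomial mixing.
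\end{remark}

\subsection{Proof Overview}

Both proofs start from uniform block factorization, as in~\cite{CLV21}. Let $U$ contain each vertex independently with probability $\theta$. Spectral independence implies that a $\theta^M$ fraction of the variance survives, on average, when $V\setminus U$ is pinned. The classical choice $\theta\approx1/\Delta$ shatters the graph and loses $\Delta^M$. We must keep $\theta$ constant. Then $G[U]$ has typical degree at most about $\theta\Delta$, but for large $n$ it also has exceptional vertices of much higher degree. Chen and Feng avoid them with a fixed partition from the local lemma. That requires pinning whole parts at once, which is where they use coupling independence.

For Theorem~\ref{thm:rel} we keep the random set and delete its exceptional vertices. A vertex is exceptional with probability $\e^{-\Omega(\eta\Delta)}$. We show that the effects of arbitrary changes to the free set inside balls of radius two, summed over all balls, are controlled up to a factor $\Delta^{O(M)}$. The exponential beats the polynomial, so the deletion is almost free.

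For Theorem~\ref{thm:mix} we first show that spectral independence survives external fields of size $O(1/M)$. This gives concentration for additive functions, and then entropic independence, so block factorization holds for entropy. Next we prove a \emph{star inequality}. It bounds the divergence at $v$ by a single-site term plus $O(1/\Delta)$ times the divergence on the free neighbors of $v$. On average $v$ has at most $\theta\Delta$ free neighbors. The inequality is linear, so it can be averaged over $U$, and for a small constant $\theta$ it becomes a contraction. Exceptional vertices need no separate treatment in this step.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. Unless another measure is indicated, $X\sim\mu$ and norms are taken in $L^2(\mu)$.

\subsection{Divergences and Correlations}

For $\nu\ll\mu$ with density $r$, let $\KL\nu\mu=\E[r\log r]$, $\Dchi\nu\mu=\E(r-1)^2$ and $\Hel(\nu,\mu)=\E(\sqrt r-1)^2$. For $f\ge0$ let $\Ent[f]=\E[f\log f]-\E f\log\E f$. We use convexity, the chain rule, data processing, and the variational inequality
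\begin{equation}\label{eq:DV}
\E_\nu[g]\le\KL\nu\mu+\log\E_\mu[\e^g].
\end{equation}
Jensen's inequality gives $\KL\nu\mu\ge-2\log\E\sqrt r$. Hence $\Hel(\nu,\mu)\le\KL\nu\mu$ and $\Var[\sqrt f]\le\Ent[f]$. Since $(r-1)^2=(\sqrt r+1)^2(\sqrt r-1)^2$,
\begin{equation}\label{eq:chiKL}
r\le b\quad\Longrightarrow\quad\Dchi\nu\mu\le4b\,\Hel(\nu,\mu)\le4b\,\KL\nu\mu.
\end{equation}

Inequality~\eqref{eq:SI} implies its dual form: under every $\mu^\tau$ and for every $f$,
\begin{equation}\label{eq:dual}
\sum_v\Var\big[\E[f\mid X_v]\big]\le M\,\Var[f].
\end{equation}
Indeed, for $g_v=\E[f\mid X_v]$ the left side equals $\Cov(f,\sum_vg_v)\le(\Var[f]\cdot M\sum_v\Var[g_v])^{1/2}$.

The \emph{maximal correlation} $\cor(Y,Z)$ is the least $s\ge0$ such that $\Cov(g(Y),h(Z))^2\le s^2\Var[g]\Var[h]$ for all $g,h$. Equivalently, $\Var[\E[g(Y)\mid Z]]\le s^2\Var[g]$ for all $g$. If $\cor(Y,Z)\le1-\gamma$, then $\Var[g+h]\le(2-\gamma)(\Var[g]+\Var[h])$. The same duality and the law of total variance then give, for $f=f(Y,Z)$,
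\begin{equation}\label{eq:twoblock}
\gamma\,\Var[f]\le\E\,\Var[f\mid Y]+\E\,\Var[f\mid Z].
\end{equation}

\subsection{Block Factorization}

For $S\subseteq V$ let $P_Sf=\E[f\mid X_{V\setminus S}]$, an orthogonal projection. Define the set functions
\[
\phi_f(S)=\E\,\Var[f\mid X_{V\setminus S}]=\|f-P_Sf\|^2,\qquad
\psi_f(S)=\E\,\Ent[f\mid X_{V\setminus S}].
\]
We drop the subscript when $f$ is clear, and write $v$ for $\{v\}$. The relaxation time is the least $T\geq 0$ such that $\phi_f(V)\le\frac Tn\sum_v\phi_f(v)$ for all $f$. For $W\subseteq S$,
\begin{align}
\phi_f(S)-\phi_f(W)&=\|P_Wf-P_Sf\|^2=\phi_{P_Wf}(S),\label{eq:phidiff}\\
\psi_f(S)-\psi_f(W)&=\E_{\tau\sim\nu_{V\setminus S}}\KL{\nu^\tau_{S\setminus W}}{\mu^\tau_{S\setminus W}},\label{eq:psidiff}
\end{align}
where in the second line $f$ is the density of a distribution $\nu$. In particular, both set functions are increasing.

For a set function $\Phi$, put $\partial_v\Phi(S)=\Phi(S\cup v)-\Phi(S\setminus v)$. Let $S[\theta]$ be the random subset of $S$ that keeps each element independently with probability $\theta$. The next two lemmas are versions of the block factorization and shattering steps of~\cite{CLV21}.

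\begin{lemma}\label{lem:block}
Suppose $\sum_{v\in S}\partial_v\Phi(S)\le M\Phi(S)$ for all $S$. Then $\Phi(S)\le\theta^{-M}\E\,\Phi(S[\theta])$ for all $S$ and all $\theta\in(0,1]$.
\end{lemma}
\begin{proof}
Let $y(\theta)=\E\,\Phi(S[\theta])$. Then $\theta y'(\theta)=\E\sum_{v\in S[\theta]}\partial_v\Phi(S[\theta])\le My(\theta)$. So $\theta^{-M}y(\theta)$ is non-increasing.
\end{proof}

If $\mu$ is $M$-spectrally independent, averaging~\eqref{eq:dual} over pinnings with free set $S$ gives
\begin{equation}\label{eq:selfbound}
\sum_{v\in S}\partial_v\phi_f(S)\le M\phi_f(S).
\end{equation}

In sums over $C$, the set $C$ always ranges over nonempty vertex sets for which $G[C]$ is connected. At most $(\e\Delta)^k$ such sets of size $k$ contain a given vertex $u$~\cite{BCKL13}. Therefore
\begin{equation}\label{eq:animals}
\sum_{C\ni u}z^{|C|}\le1\qquad\text{for }0\le z\le\frac1{2\e\Delta}.
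\end{equation}

\begin{lemma}\label{lem:cluster}
If $\mu$ is an $M$-spectrally independent Gibbs distribution, then for all $f$, $S$ and $p\in(0,1]$,
\[
\phi_f(S)\le p^{-M}\sum_{C\subseteq S}p^{|C|}\phi_f(C).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:block} with $\theta=p$. Given the spins outside $S[p]$, the components of $G[S[p]]$ are independent. By the Efron--Stein inequality, $\phi_f(S[p])$ is at most the sum of $\phi_f$ over these components. A given $C$ is a component with probability at most $p^{|C|}$.
\end{proof}

\subsection{Sources of Spectral Independence}

\begin{lemma}[see \cite{CF24,AJKPV24}]\label{lem:toSI}
Each of the following implies $M$-spectral independence:
\textup{(i)} $M$-coupling independence;
\textup{(ii)} $M$-approximate tensorization of variance for all $\mu^\tau$.
\end{lemma}
\begin{proof}
Work under $\mu^\tau$ and write $g=\sum_vg_v(X_v)$. For (ii), observe that $\phi_g(v)\le\Var[g_v]$.

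For (i), consider the map $(g_v)_v\mapsto(\E[g\mid X_v])_v$ on tuples of centered functions. It is self-adjoint, with quadratic form $\Var[g]$. Take an eigenvector for its top eigenvalue $s$. Choose $v$ to maximize $\osc(g_v)/\rho(v)$, where $\osc$ is the maximum minus the minimum on the support. Coupling the two conditionings at which $g_v$ is extreme gives $s\cdot\osc(g_v)\le\frac{\osc(g_v)}{\rho(v)}M\rho(v)$. Hence $s\le M$.
\end{proof}

\section{Proof of Relaxation Time Comparison Result}\label{sec:rel}

Assume the hypotheses of Theorem~\ref{thm:rel}. We may suppose that $R_\eta:=\Trel^{(\eta)}(\mu)/n$ is finite. Fix $f$, and set $\phi=\phi_f$, $\cE=\sum_v\phi(v)$ and $p=1/(22\Delta)$. Averaging over pinnings gives
\begin{equation}\label{eq:easy}
\phi(S)\le R_\eta\sum_{v\in S}\phi(v)\qquad\text{for all }S\in D(\eta).
\end{equation}
Since $22>8\e$, inequality~\eqref{eq:animals} gives
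\begin{equation}\label{eq:four}
\sum_{C\ni u}4^{|C|}p^{|C|}\le1\qquad\text{for all }u\in V.
\end{equation}
Let $B_v$ be the ball of radius two around $v$, so $|B_v|\le2\Delta^2$. Define the \emph{local oscillation}
\[
O_v(S)=\phi(S\cup B_v)-\phi(S\setminus B_v).
\]
It depends only on $S\setminus B_v$, and $O_v(S)\ge\partial_v\phi(S)$ by monotonicity.

\begin{lemma}\label{lem:osc}
For every $S\subseteq V$, we have $\sum_vO_v(S)\le64\Delta^6p^{-2M}\left(R_\eta\cE+\Var[f]\right)$.
\end{lemma}

The lemma is proved in Section~\ref{sec:osc}. We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Let $\theta=\eta/2$ and $U=V[\theta]$. Let $H=\{v\in U:|N(v)\cap U|>\eta\Delta\}$. By the Chernoff bound, $\Pr[v\in H]\le\e^{-\eta\Delta/6}$. Since $U\setminus H\in D(\eta)$, Lemma~\ref{lem:block} and~\eqref{eq:easy} give
\begin{equation}\label{eq:ends}
\E\,\phi(U)\ge\theta^M\Var[f],\qquad\E\,\phi(U\setminus H)\le\theta R_\eta\cE.
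\end{equation}

To interpolate, take independent uniform labels $\xi_u\in[0,1]$ and let $U_t=U\setminus\{u\in H:\xi_u\le t\}$. Differentiating in $t$ conditionally on $U$ yields
\[
\E\,\phi(U)-\E\,\phi(U\setminus H)=\int_0^1\sum_v\E\big[\one[v\in H]\,\partial_v\phi(U_t)\big]\,dt
\le\int_0^1\sum_v\E\big[\one[v\in H]\,O_v(U_t)\big]\,dt.
\]
The event $v\in H$ is determined by $U\cap(N(v)\cup v)$. The event $u\in U_t$ is determined by $\xi_u$ and $U\cap(N(u)\cup u)$. If $u\notin B_v$, these two closed neighborhoods are disjoint. So $\one[v\in H]$ is independent of $U_t\setminus B_v$, and hence of $O_v(U_t)$. Lemma~\ref{lem:osc} and~\eqref{eq:ends} now give
\[
\theta^M\Var[f]\le\theta R_\eta\cE+\zeta\left(R_\eta\cE+\Var[f]\right),\qquad\zeta=64\Delta^6(22\Delta)^{2M}\e^{-\eta\Delta/6}.
\]
The hypotheses $\eta\Delta\ge72M\log\Delta$ and $\Delta\ge2$ imply $\Delta\ge192$ and $\theta\ge1/\Delta$. Thus $3\zeta\le\Delta^{7+4M-12M}\le\Delta^{-M}\le\theta^M\le\theta$. We obtain $\frac23\theta^M\Var[f]\le\frac43\theta R_\eta\cE$, which is the claim.
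\end{proof}

\subsection{Spectral Independence for Blocks}

We need an extension of~\eqref{eq:selfbound} from vertices to overlapping blocks. A loss polynomial in $\Delta$ is affordable here.

\begin{lemma}\label{lem:blockSI}
Let $(T_i)_i$ be a finite family of nonempty subsets of $V$, with weights $w_i\ge0$. Put $\omega=\max_u\sum_{i:u\in T_i}w_i|T_i|$. Then for every $S$,
\[
\sum_iw_i\big(\phi(S)-\phi(S\setminus T_i)\big)\le\omega\,p^{-M}\phi(S).
\]
\end{lemma}
\begin{proof}
Let $F_i=P_{S\setminus T_i}f-P_Sf$ and $F=\sum_iw_iF_i$. By~\eqref{eq:phidiff}, the left side equals
\[
\Sigma:=\sum_iw_i\|F_i\|^2=\langle f-P_Sf,F\rangle\le\phi(S)^{1/2}\|F\|.
\]
If $C\subseteq S$ misses $T_i$, then $P_CF_i=F_i$. So by Cauchy--Schwarz,
\[
\phi_F(C)\le\Big\|\sum_{i:T_i\cap C\ne\emptyset}w_iF_i\Big\|^2\le\omega|C|\sum_{i:T_i\cap C\ne\emptyset}\frac{w_i\|F_i\|^2}{|T_i|}.
\]
By~\eqref{eq:four}, $\sum_{C:C\cap T_i\ne\emptyset}|C|p^{|C|}\le|T_i|$. Since $P_SF=0$, Lemma~\ref{lem:cluster} gives $\|F\|^2=\phi_F(S)\le\omega p^{-M}\Sigma$. Therefore $\Sigma^2\le\phi(S)\,\omega p^{-M}\Sigma$.
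\end{proof}

\subsection{Bound the Local Oscillations (Proof of Lemma~\ref{lem:osc})}\label{sec:osc}

First, every $T\subseteq V$ satisfies
\begin{equation}\label{eq:crude}
\phi(T)\le2^{|T|}R_\eta\sum_{u\in T}\phi(u).
\end{equation}
If $|T|\le2M$, then $T\in D(\eta)$ and~\eqref{eq:easy} applies. If $k=|T|>2M$, rewrite~\eqref{eq:selfbound} as $(k-M)\phi(T)\le\sum_{u\in T}\phi(T\setminus u)$. Then~\eqref{eq:crude} follows by induction, because $(k-1)/(k-M)\le2$.

Fix $v$. Let $W=S\setminus B_v$ and $g=P_Wf$. By~\eqref{eq:phidiff}, $O_v(S)=\phi_g(W\cup B_v)$. Also $\phi_g(C)=0$ for $C\subseteq W$. So Lemma~\ref{lem:cluster} gives
\begin{equation}\label{eq:Ov}
O_v(S)\le p^{-M}\sum_{C:C\cap B_v\ne\emptyset}p^{|C|}\phi_g(C).
\end{equation}
Let $C^+$ consist of $C$ and all its neighbors, and let $W'=W\setminus C^+$. The sets $C$ and $W'$ are disjoint and no edge joins them, so $P_C$ and $P_{W'}$ commute. Hence
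\begin{align}
\phi_g(C)&\le2\|(I-P_C)P_{W'}f\|^2+2\|P_Wf-P_{W'}f\|^2\notag\\
&\le2\phi(C)+2\big(\phi(W)-\phi(W')\big)\notag\\
&\le2\phi(C)+2\big(\phi(S)-\phi(S\setminus(B_v\cup C^+))\big).\label{eq:split}
\end{align}

We sum the two terms of~\eqref{eq:split} with weight $p^{|C|}$ over all pairs $(v,C)$ with $C\cap B_v\ne\emptyset$. A given $C$ occurs in at most $2\Delta^2|C|$ pairs. By~\eqref{eq:crude} and~\eqref{eq:four},
\[
\sum_{(v,C)}p^{|C|}\phi(C)\le2\Delta^2R_\eta\sum_u\phi(u)\sum_{C\ni u}|C|2^{|C|}p^{|C|}\le2\Delta^2R_\eta\cE.
\]
For the second term, apply Lemma~\ref{lem:blockSI} to the sets $B_v\cup C^+$, which have size at most $4\Delta^2|C|$. To bound $\omega$, fix $u$ and use~\eqref{eq:four} in two cases.
\begin{itemize}
\item If $u\in B_v$, there are at most $2\Delta^2$ choices of $v$, and $C$ contains one of at most $2\Delta^2$ vertices. These pairs contribute at most $2\Delta^2\cdot2\Delta^2\cdot4\Delta^2=16\Delta^6$.
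\item If $u\in C^+$, then $C$ contains one of at most $2\Delta$ vertices, and there are at most $2\Delta^2|C|$ choices of $v$. These pairs contribute at most $2\Delta\cdot2\Delta^2\cdot4\Delta^2=16\Delta^5$.
\end{itemize}
So $\omega\le32\Delta^6$. Substituting in~\eqref{eq:Ov},
\[
\sum_vO_v(S)\le4\Delta^2p^{-M}R_\eta\cE+64\Delta^6p^{-2M}\phi(S).
\]
Since $\phi(S)\le\Var[f]$, the lemma follows.\qed

\section{Proof of Optimal Mixing Result}\label{sec:mix}

In this section $\mu$ is $K$-tame and $M$-spectrally independent. Put $\kappa=1-K^{-1/\Delta}$, so that
\begin{equation}\label{eq:kappa}
\kappa\le\frac\kappa{1-\kappa}=K^{1/\Delta}-1\le\frac K\Delta.
\end{equation}
Adding the constraints at $u$ one at a time shows that $1/K\le Z_u^x\le1$. So every local distribution is defined, and $\pi_u^x\le K\pi_u$.

Both hypotheses are \emph{inherited under pinning}. Indeed, if $\tau$ has free set $S$, then $\mu_S^\tau$ is a spin system on $G[S]$. Its field at $u$ is the local distribution given the pinned neighbors of $u$, restricted to its support. Its local distributions are local distributions of the original system. Every statement below therefore applies to $\mu_S^\tau$ with the same $K$, $M$ and $\Delta$.

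We fix the constants
\[
R=(10^6K^4M^2)^M,\qquad\Gamma=2K^4R,\qquad\Lambda=550K^8\Gamma^2.
\]
The proof uses three ingredients. The first collects elementary consequences of tameness.

\begin{lemma}\label{lem:local}
For every vertex $v$ the following hold.
\begin{enumerate}
\item[(a)] $\mu_v^\sigma(c)\le K^2\mu_v(c)$ for every $c$ and every pinning $\sigma$ that leaves $v$ free.
\item[(b)] $\cor(X_v,X_{V\setminus v})\le1-1/(2K^2)$.
\item[(c)] If $x$ and $y$ differ at one neighbor of $v$, then $\pi_v^x$ and $\pi_v^y$ have total variation distance at most $2K/\Delta$.
\item[(d)] For $u\in N(v)$, under any pinning with free set $\{u,v\}$, we have $\cor(X_u,X_v)\le K^2/\Delta$.
\end{enumerate}
\end{lemma}

The second is entropic independence, in the sense of~\cite{AJKPV22}. It does not use the graph.

\begin{proposition}[Entropic Independence]\label{prop:EI}
Let $\mu$ be any $M$-spectrally independent distribution on a finite product space. Suppose that $\mu_v(c\mid X_{V\setminus v})\le b\,\mu_v(c)$ almost surely, for all $v$ and $c$. Then every $\nu\ll\mu$ satisfies
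\[
\sum_v\KL{\nu_v}{\mu_v}\le24b^2M\,\KL\nu\mu.
\]
\end{proposition}

The third is the star inequality. What matters is the factor $1/\Delta$ in its last term.

\begin{proposition}[Star Inequality]\label{prop:star}
Let $v\in V$, $N=N(v)$ and $\nu\ll\mu$. Put
\[
I_1=\E_{X\sim\nu}\KL{\nu_v(\cdot\mid X_N)}{\mu_v(\cdot\mid X_N)},\qquad
I_2=\E_{X\sim\nu}\KL{\nu_N(\cdot\mid X_v)}{\mu_N(\cdot\mid X_v)}.
\]
Then $\KL{\nu_v}{\mu_v}\le\Lambda I_1+\frac\Lambda\Delta I_2$.
\end{proposition}

These are proved in Sections~\ref{sec:local}, \ref{sec:EI} and~\ref{sec:star}, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
By inheritance it suffices to treat $\mu$. Let $f$ be the density of a distribution $\nu$, and let $\psi=\psi_f$.

\emph{Reduction to a random set.} By Lemma~\ref{lem:local}(a), Proposition~\ref{prop:EI} applies to every pinned system with $b=K^2$. Averaging over pinnings with~\eqref{eq:psidiff} gives $\sum_{v\in S}\partial_v\psi(S)\le24K^4M\psi(S)$. Take $\theta=1/(2\Lambda)$. Lemma~\ref{lem:block} yields
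\begin{equation}\label{eq:entblock}
\Ent[f]\le(2\Lambda)^{24K^4M}\,\E\,\psi(V[\theta]).
\end{equation}

\emph{Contraction on the random set.} Let $v\notin S$. Apply Proposition~\ref{prop:star} to $\nu^\tau$ and $\mu^\tau$, where $\tau$ has free set $S\cup v$, and average over $\tau$ drawn from $\nu$. By~\eqref{eq:psidiff}, the three divergences average to $\partial_v\psi(S)$, $\partial_v\psi(S\setminus N(v))$ and $\psi(S)-\psi(S\setminus N(v))$. Once $N(v)$ is pinned, pinning further vertices does not change the law of $X_v$ under $\mu$. Convexity therefore gives $\partial_v\psi(S\setminus N(v))\le\psi(v)$. Thus
\begin{equation}\label{eq:rec}
\partial_v\psi(S)\le\Lambda\psi(v)+\frac\Lambda\Delta\big(\psi(S)-\psi(S\setminus N(v))\big).
\end{equation}
Define
\[
y_v=\max_{U\subseteq V}\E\,\partial_v\psi(U[\theta]).
\]
The maximum is attained at a set that does not contain $v$. For any $U$ and $u$,
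\[
\E\big[\psi(U[\theta])-\psi(U[\theta]\setminus u)\big]=\Pr[u\in U[\theta]]\cdot\E\,\partial_u\psi(U[\theta])\le\theta y_u.
\]
The set $U[\theta]\setminus u$ has the law of $(U\setminus u)[\theta]$. Removing vertices one at a time, we get for all $U,T\subseteq V$ that
\begin{equation}\label{eq:tele}
\E\big[\psi(U[\theta])-\psi(U[\theta]\setminus T)\big]\le\theta\sum_{u\in T}y_u.
\end{equation}
Average~\eqref{eq:rec} over $S=U[\theta]$ for a maximizing $U$, and use~\eqref{eq:tele} with $T=N(v)$. This gives
\[
y_v\le\Lambda\psi(v)+\frac1{2\Delta}\sum_{u\in N(v)}y_u.
\]
Summing over $v$ shows $\sum_vy_v\le2\Lambda\sum_v\psi(v)$. By~\eqref{eq:tele} with $U=T=V$, we conclude that $\E\,\psi(V[\theta])\le\sum_v\psi(v)$. With~\eqref{eq:entblock}, this proves approximate tensorization with
\[
C=(2\Lambda)^{24K^4M}=\exp\left(O(K^4M^2\log(KM))\right).
\]

\emph{Mixing time.} An update at $v$ lowers $\KL\nu\mu$ by exactly $\psi(v)$. By convexity, each Glauber step multiplies the divergence by at most $1-1/(Cn)$. A burn-in removes the dependence on the initial divergence, as follows.

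After $\lceil n\log(2n/\eps)\rceil$ steps every vertex has been updated, except with probability at most $\eps/2$. Condition on a sequence of chosen vertices that covers $V$, and let $\nu$ now be the law of the resulting state. Considering the last update of each vertex gives $\nu(\sigma)\le K^n\prod_v\pi_v(\sigma_v)$.

Take an edge $uv$ whose last update is at $u$. Just before that update, let $c$ be the spin of $v$, and let $\pi'$ be the local distribution at $u$ given its other neighbors. Since $-z\log z\le1-z$, the conditional expectation of the final value of $-\log A_{uv}$ is
\[
\frac{\E_{a\sim\pi'}[-A_{uv}(a,c)\log A_{uv}(a,c)]}{\E_{a\sim\pi'}[A_{uv}(a,c)]}\le\frac\kappa{1-\kappa}\le\frac K\Delta.
\]
The normalizing constant of $\mu$ is at most $1$. Hence $\KL\nu\mu\le n\log K+|E|K/\Delta\le2Kn$. After $\lceil Cn\log(4Kn/\eps^2)\rceil$ further steps the divergence is at most $\eps^2/2$. By Pinsker's inequality the total variation distance is then at most $\eps/2$. Averaging over the sequence of chosen vertices finishes the proof.
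\end{proof}

\subsection{Local Estimates (Proof of Lemma~\ref{lem:local})}\label{sec:local}

\emph{Parts (a) and (b).} Consider the kernel $Q(c,c')=\E[\mu_v(c'\mid X_{V\setminus v})\mid X_v=c]$, which is reversible with respect to $\mu_v$. Since $Z_v^x\le1$,
\[
Q(c,c')\ge\pi_v(c')\,\E\Big[\prod_{u\in N(v)}A_{uv}(X_u,c')\Bigm|X_v=c\Big].
\]
Reveal the neighbors one at a time. The conditional law of the next spin is a mixture of local distributions, so each factor has conditional mean at least $K^{-1/\Delta}$. Thus $Q(c,c')\ge\pi_v(c')/K$. Averaging over $c$ gives $\mu_v\ge\pi_v/K$. Since $\mu_v^\sigma\le K\pi_v$, part (a) follows.

We also get $Q(c,\cdot)\ge K^{-2}\mu_v$. So for centered $g=g(X_v)$ we have $\|P_vg\|^2=\langle g,Qg\rangle\le(1-K^{-2})\|g\|^2$. This proves (b).

\emph{Part (c).} Let $\pi'$ be the local distribution that omits the neighbor in question. Both $\pi_v^x$ and $\pi_v^y$ have the form $\pi'A/\E_{\pi'}A$, with $0\le A\le1$ and $\E_{\pi'}A\ge1-\kappa$. The distance of such a distribution from $\pi'$ is $\E_{\pi'}(1-A/\E_{\pi'}A)_+\le\E_{\pi'}(1-A)\le\kappa$. Now use~\eqref{eq:kappa}.

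\emph{Part (d).} The joint law of $(X_v,X_u)$ is $\pi'(c)\pi''(a)A(c,a)/z$, where $\pi'$ and $\pi''$ are local distributions and $A=A_{vu}$. Let $J=1-A$. By tameness, $\E_{\pi'}J(\cdot,a)\le\kappa$ and $\E_{\pi''}J(c,\cdot)\le\kappa$ for all $a$ and $c$. In particular $z$ and $z_a:=\E_{\pi'}A(\cdot,a)$ lie in $[1-\kappa,1]$. Shift $g=g(X_v)$ so that $\E_{\pi'}g=0$. Then
\[
\E[g\mid X_u=a]^2=\frac{(\E_{\pi'}[J(\cdot,a)g])^2}{z_a^2}\le\frac{\kappa\,\E_{\pi'}[J(\cdot,a)g^2]}{z_a^2}.
\]
Averaging with $\Pr[X_u=a]=\pi''(a)z_a/z$ gives $\Var[\E[g\mid X_u]]\le\kappa^2(1-\kappa)^{-2}\E_{\pi'}g^2$. The law of $X_v$ is at least $(1-\kappa)\pi'$ pointwise, so $\Var[g]\ge(1-\kappa)\E_{\pi'}g^2$. Hence $\cor(X_u,X_v)^2\le\kappa^2(1-\kappa)^{-3}\le K^3/\Delta^2$.\qed

\subsection{Correlation along an Edge}

Theorem~\ref{thm:rel} lets us extend Lemma~\ref{lem:local}(d) to arbitrary pinnings.

\begin{lemma}\label{lem:gap}
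The distribution $\mu$ satisfies $R$-approximate tensorization of variance.
\end{lemma}
\begin{proof}
Suppose first that $\Delta\ge288KM\log\Delta$, and take $\eta=1/(4K)$. Fix a pinning with free set $S\in D(\eta)$. The local distributions define the Glauber dynamics on all of $\prod_{v\in S}L_v$. By Lemma~\ref{lem:local}(c), two states at Hamming distance one can be coupled so that their expected distance after one step is at most
\[
1-\frac1n+\frac{\eta\Delta}n\cdot\frac{2K}\Delta=1-\frac1{2n}.
\]
Path coupling~\cite{BD97} extends this contraction to all pairs of states. A contraction by $1-\gamma$ implies a spectral gap of at least $\gamma$~\cite[Theorem 13.1]{LP17}. So $\Trel^{(\eta)}(\mu)\le2n$, and Theorem~\ref{thm:rel} gives the constant $4(8K)^{M-1}\le R$.

Otherwise $\Delta<(288KM)^2$, because $\log\Delta\le\sqrt\Delta$. Apply Lemma~\ref{lem:local}(b) and~\eqref{eq:twoblock} under pinnings with free set $T\ni v$. This gives $\phi(T)\le2K^2(\phi(v)+\phi(T\setminus v))$. By induction, $\phi(T)\le(2K^2)^{|T|}\sum_{u\in T}\phi(u)$. Now use Lemma~\ref{lem:cluster} with $p=1/(12K^2\Delta)$, and then~\eqref{eq:animals}. The resulting constant is $(12K^2\Delta)^M\le R$.
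\end{proof}

\begin{lemma}\label{lem:edge}
For every edge $uv$, under every pinning that leaves $u$ and $v$ free, $\cor(X_u,X_v)\le\Gamma/\Delta$.
\end{lemma}
\begin{proof}
By inheritance we may take the pinning to be empty. Let $g=g(X_v)$ and $h=h(X_u)$ have variance one. The function $P_vg$ depends only on $X_{N(v)}$. For $w\in N(v)$, Lemma~\ref{lem:local}(d) gives
\[
\phi_{P_vg}(w)\le\phi_{P_vg}(\{v,w\})\le\frac{K^4}{\Delta^2}\phi_g(\{v,w\})\le\frac{K^4}{\Delta^2}.
\]
By Lemma~\ref{lem:gap}, $\Var[P_{\{u,v\}}g]\le\Var[P_vg]\le RK^4/\Delta$. The same bound holds for $P_{\{u,v\}}h$. Using Lemma~\ref{lem:local}(d) again,
\[
|\Cov(g,h)|\le\E\,\big|\Cov(g,h\mid X_{V\setminus\{u,v\}})\big|+\big|\Cov(P_{\{u,v\}}g,P_{\{u,v\}}h)\big|\le\frac{K^2+RK^4}\Delta\le\frac\Gamma\Delta.\qedhere
\]
\end{proof}

\subsection{The Star Inequality (Proof of Proposition~\ref{prop:star})}\label{sec:star}

Only the spins on $N\cup v$ matter, so we replace $\mu$ and $\nu$ by their marginals there. Let $\widehat\nu=\E_{X\sim\nu}\,\mu_v(\cdot\mid X_N)$ be the law of $X_v$ after one update at $v$. Put $\chi=\Dchi{\widehat\nu}{\mu_v}$. By Lemma~\ref{lem:local}(a), $\widehat\nu\le K^2\mu_v$.

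\paragraph{Step 1: reduction to $\chi$.}
Convexity gives $\KL{\nu_v}{\widehat\nu}\le I_1$. By~\eqref{eq:DV} with reference measure $\widehat\nu$,
\begin{equation}\label{eq:step1}
\KL{\nu_v}{\mu_v}=\KL{\nu_v}{\widehat\nu}+\E_{\nu_v}\log\frac{\widehat\nu}{\mu_v}\le2\KL{\nu_v}{\widehat\nu}+\log(1+\chi)\le2I_1+\chi.
\end{equation}

\paragraph{Step 2: a bound without the factor $1/\Delta$.}
Let $r$ be the density of $\nu$. Apply~\eqref{eq:twoblock} to $\sqrt r$, using Lemma~\ref{lem:local}(b). Then bound each conditional variance of $\sqrt r$ by the conditional entropy of $r$. This gives $\Var[\sqrt r]\le2K^2(I_1+I_2)$. By data processing,
\[
\Hel(\widehat\nu,\mu_v)\le\Hel(\nu,\mu)=2(1-\E\sqrt r)\le2\Var[\sqrt r].
\]
So~\eqref{eq:chiKL} gives $\chi\le16K^4(I_1+I_2)$. The chain rule says $\KL{\nu_N}{\mu_N}+I_1=\KL{\nu_v}{\mu_v}+I_2$. With~\eqref{eq:step1}, we get
\begin{equation}\label{eq:step2}
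\KL{\nu_N}{\mu_N}\le I_1+I_2+\chi\le17K^4(I_1+I_2).
\end{equation}

\paragraph{Step 3: gaining the factor $1/\Delta$.}
We claim that
\begin{equation}\label{eq:step3}
\chi\le\frac{32K^4\Gamma^2}\Delta\KL{\nu_N}{\mu_N}.
\end{equation}
The proof combines exponential tilting with a coordinate-by-coordinate comparison, in the style of Marton's transportation method~\cite{Mar96}.

Let $g=\widehat\nu/\mu_v-1$ and $F(X_N)=\E_\mu[g(X_v)\mid X_N]$. Then $\E_\mu g^2=\chi$, $\E_\mu F=0$ and $\E_\nu F=\chi$. Also $\osc(g)\le K^2$. By Lemma~\ref{lem:local}(c), changing one coordinate changes $F$ by at most $2K^3/\Delta$. Set
\[
t=\frac\Delta{16K^4\Gamma^2},\qquad\widetilde\mu\propto\e^{tF}\mu_N.
\]
One coordinate changes $tF$ by at most $1/2$.

Enumerate $N=\{u_1,\dots,u_d\}$ and let $m_i=\E_\mu[g(X_v)\mid X_{u_1},\dots,X_{u_i}]$. Thus $m_0=0$ and $m_d=F$. Fix a feasible value $\sigma$ of the first $i-1$ spins, and write $u=u_i$. Given any feasible extension of $\sigma$ to $N\setminus u$, the law of $X_u$ under $\widetilde\mu$ is at most $\e^{1/2}$ times its law under $\mu$. The latter is at most $K^2\mu_u^\sigma$, by Lemma~\ref{lem:local}(a) for the system pinned by $\sigma$. Averaging over extensions gives $\widetilde\mu_u^\sigma\le2K^2\mu_u^\sigma$.

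By Lemmas~\ref{lem:edge} and~\ref{lem:local}(a),
\[
\Var_{\mu^\sigma}[m_i]\le\frac{\Gamma^2}{\Delta^2}\Var_{\mu^\sigma}[g]\le\frac{\Gamma^2K^2\chi}{\Delta^2}.
\]
Since $\E_{\mu^\sigma}m_i=m_{i-1}$, Cauchy--Schwarz and~\eqref{eq:chiKL} give
\[
\big(\E_{\widetilde\mu^\sigma}[m_i-m_{i-1}]\big)^2\le\Dchi{\widetilde\mu_u^\sigma}{\mu_u^\sigma}\Var_{\mu^\sigma}[m_i]\le\frac{8K^4\Gamma^2\chi}{\Delta^2}\KL{\widetilde\mu_u^\sigma}{\mu_u^\sigma}.
\]
Average over $\sigma$ drawn from $\widetilde\mu$ and sum over $i\le d\le\Delta$. Cauchy--Schwarz and the chain rule yield
\[
(\E_{\widetilde\mu}F)^2\le\frac{8K^4\Gamma^2\chi}\Delta\KL{\widetilde\mu}{\mu_N}=\frac\chi{2t}\KL{\widetilde\mu}{\mu_N}.
\]
Now $\KL{\widetilde\mu}{\mu_N}+\log\E_\mu\e^{tF}=t\,\E_{\widetilde\mu}F$, and both terms on the left are nonnegative. It follows that $\E_{\widetilde\mu}F\le\chi/2$, and then that $\log\E_\mu\e^{tF}\le t\chi/2$. Finally, \eqref{eq:DV} gives $t\chi=t\,\E_\nu F\le\KL{\nu_N}{\mu_N}+t\chi/2$. This is~\eqref{eq:step3}.

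Combining~\eqref{eq:step1}, \eqref{eq:step2} and~\eqref{eq:step3}, we obtain
\[
\KL{\nu_v}{\mu_v}\le2I_1+\frac{544K^8\Gamma^2}\Delta(I_1+I_2)\le\Lambda I_1+\frac\Lambda\Delta I_2,
\]
as required.\qed

\section{Establish Entropic Independence via Small External Fields}\label{sec:EI}

This section proves Proposition~\ref{prop:EI}. For Boolean distributions, entropic independence was derived from spectral independence and marginal stability in~\cite{CE22,CFYZ22}. Proposition~\ref{prop:EI} is a multi-spin counterpart of those results. Its main step is the following lemma, which is in the spirit of the trickle-down arguments of~\cite{AKV24,CCCYZ25}.

\begin{lemma}\label{lem:tilt}
Let $\mu$ be $M$-spectrally independent, let $h_v:L_v\to[0,1]$, and let $\mu^{(t)}\propto\exp(t\sum_vh_v)\,\mu$. For $0\le t\le1/(10M)$, the distribution $\mu^{(t)}$ is $3M$-spectrally independent.
\end{lemma}
\begin{proof}
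We may assume that $\mu$ is not a point mass. Let $s(t)$ be the best constant in~\eqref{eq:SI} for $\mu^{(t)}$. It is attained, being a maximum of finitely many eigenvalues. It is continuous, because changing $t$ by $\delta$ changes every variance by a factor of at most $\e^{n|\delta|}$.

Put $m(t)=2M+10M^2t$. On our interval $m(t)\le3M$, so $m'>m^2$. We show that $s(t)<m(t)$ throughout. This holds at $t=0$. If it fails, let $t_0>0$ be the first time at which $s(t_0)=m(t_0)$. Choose an extremal pinning $\tau$ and extremal functions $g_v$ at time $t_0$. Normalize them so that $\E g_v=0$ and $\sum_v\Var[g_v]=1$ under $(\mu^{(t_0)})^\tau$. With $g=\sum_vg_v$, define
\[
\Theta(t)=m(t)\sum_v\Var_{(\mu^{(t)})^\tau}[g_v]-\Var_{(\mu^{(t)})^\tau}[g].
\]
Then $\Theta>0$ before $t_0$ and $\Theta(t_0)=0$. Hence $\Theta'(t_0)\le0$.

From now on work under $(\mu^{(t_0)})^\tau$. Write $m=m(t_0)$ and $Y=m\sum_ug_u^2-g^2$. Since $\E Y=0$ and all $g_u$ are centered,
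\[
\Theta'(t_0)=m'+\sum_v\E\big[h_v(X_v)\,\E[Y\mid X_v]\big].
\]
Conditioning on $X_v$ is again a pinning, so $\Var[g\mid X_v]\le m\sum_u\Var[g_u\mid X_v]$. Hence $\E[Y\mid X_v]\ge-\E[g\mid X_v]^2$. Using $0\le h_v\le1$ and~\eqref{eq:dual} with constant $m$,
\[
\Theta'(t_0)\ge m'-\sum_v\Var\big[\E[g\mid X_v]\big]\ge m'-m\Var[g]=m'-m^2>0.
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:EI}]
Note that $b\ge1$. Let $r_v=\nu_v/\mu_v$, $g_v=\min\{r_v,2\}-1\in[-1,1]$, and $g=\sum_vg_v(X_v)$. Put
\[
\Xi:=\E_\nu g-\E_\mu g=\sum_v\E_\mu\big[(r_v-1)^2\one[r_v\le2]+(r_v-1)\one[r_v>2]\big]\ge\sum_v\E_\mu g_v^2.
\]

We first bound $\Xi$. Let $0\le t\le1/(20M)$ and consider the distribution proportional to $\e^{tg}\mu$. It is $3M$-spectrally independent, by Lemma~\ref{lem:tilt} with $h_v=(g_v+1)/2$. Conditioning on the other spins shows that its marginal at $v$ is at most $\e^{2t}b\mu_v\le\frac43b\mu_v$. So the variance of $g$ under it is at most $4Mb\,\Xi$. This variance is the second derivative of $\log\E_\mu\e^{tg}$, and therefore
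\[
\log\E_\mu\e^{t(g-\E_\mu g)}\le2Mb\,t^2\,\Xi.
\]
Take $t=1/(20Mb)$. By~\eqref{eq:DV}, $\KL\nu\mu\ge t\Xi-2Mbt^2\Xi=\frac9{10}t\Xi$. Hence $\Xi\le23Mb\,\KL\nu\mu$.

Next we treat large values of $r_v$. Let $k_v=\one[r_v>2]\log r_v\ge0$. When the spins are revealed in order, the conditional law of $X_v$ is at most $b\mu_v$. Thus
\[
\E_\mu\exp\Big(\sum_vk_v\Big)\le\prod_v\big(1+b\,\E_\mu[(r_v-1)\one[r_v>2]]\big).
\]
By~\eqref{eq:DV}, $\sum_v\E_\mu[r_vk_v]\le\KL\nu\mu+b\sum_v\E_\mu[(r_v-1)\one[r_v>2]]$.

Finally, $r\log r-r+1$ is at most $(r-1)^2$ for $r\le2$, and at most $r\log r$ for $r>2$. Consequently
\[
\sum_v\KL{\nu_v}{\mu_v}\le\KL\nu\mu+b\,\Xi\le24b^2M\,\KL\nu\mu.\qedhere
\]
\end{proof}

\section{Hardcore Model in Bipartite Graphs}\label{sec:hardcore}

We use the following result as the spectral input.

\begin{lemma}[{\cite[Theorem 5]{CF24}}]\label{lem:CFhardcore}
Under the hypotheses of Theorem~\ref{thm:hardcore}, $\Trel(\mu)\le M_0n$ for a constant $M_0=M_0(\delta,\beta)\ge1$.
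\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hardcore}]
Apart from frozen vertices, a pinned distribution is the hardcore model on an induced subgraph $G'$. Add to $G'$ a disjoint star with $\Delta_L$ leaves and its center on the left. The new graph is $\beta$-balanced and has left maximum degree exactly $\Delta_L$. By Lemma~\ref{lem:CFhardcore}, its hardcore model satisfies $M_0$-approximate tensorization of variance. Restricting to functions of the spins on $G'$ gives the same inequality for $G'$. So $\mu$ is $M_0$-spectrally independent by Lemma~\ref{lem:toSI}.

Let $\Delta=\max\{\Delta_L,\Delta_R\}$. Every local distribution occupies its vertex with probability at most $\lambda/(1+\lambda)$. The expectation in Definition~\ref{def:tame} is therefore at least $1/(1+\lambda)\ge\e^{-\lambda}$. For $d\ge3$ we have $d\lambda_c(d)=\frac d{d-2}(1+\frac1{d-2})^{d-1}\le12$. So $\lambda\Delta\le12\beta$, and the system is $\e^{12\beta}$-tame. Theorem~\ref{thm:mix} applies.
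\end{proof}

\section{List Coloring}\label{sec:coloring}

\begin{proof}[Proof of Proposition~\ref{prop:coloring}]
Take $\pi_v$ uniform on $L_v$ and $A_{uv}(a,c)=\one[a\ne c]$. Every local distribution is uniform on at least $s=\max\{2,\delta\Delta\}$ colors. The expectation in Definition~\ref{def:tame} is thus at least $1-1/s\ge\e^{-2/s}\ge\e^{-2/(\delta\Delta)}$. So the system is $\e^{2/\delta}$-tame, and Theorem~\ref{thm:mix} applies.
\end{proof}

It remains to quote the two spectral inputs.

\begin{lemma}[{\cite[Section 9]{CF24}}, based on \cite{FGYZ21}]\label{lem:CFcolor}
Let $\delta\in(0,1/2)$ and let $G$ be triangle-free with maximum degree $\Delta\ge3$. If $|L_v|-\deg(v)\ge(\alpha^\star+\delta-1)\Delta$ for all $v$, then $\mu$ is $O(1/\delta)$-coupling independent.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1 and the remark in Section 2]{Yan26}}]\label{lem:Yang}
For every $\delta>0$ there are $\Delta_0(\delta)$ and $c_\delta>0$ such that the following holds. Let $G$ have maximum degree at most $\Delta$, where $\Delta\ge\Delta_0(\delta)$, and let $q\ge(1+1/\e+\delta)\Delta$. For every pinning $\tau$ with nonempty free set $S$, the Glauber dynamics on $\mu^\tau_S$ has spectral gap at least $c_\delta/|S|$.
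\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:general} and~\ref{thm:trianglefree}]
We may assume $\Delta_0(\delta)\ge6$ in Theorem~\ref{thm:general}, and $\delta<1/2$ in Theorem~\ref{thm:trianglefree}. In both cases $|L_v|-\deg(v)\ge\max\{2,\Delta/3\}$. Lemma~\ref{lem:toSI} turns Lemmas~\ref{lem:Yang} and~\ref{lem:CFcolor}, respectively, into $O_\delta(1)$-spectral independence. Now apply Proposition~\ref{prop:coloring}.
\end{proof}

\begin{remark}
Yang states the main theorem for the empty pinning. The cited remark records that its proof applies unchanged to all pinnings, and Theorem~\ref{thm:general} is the only result here that uses this. A separate input for general graphs is the main theorem of Li and Oveis Gharan~\cite{LO26}. Its hypothesis $|L_v|\ge\deg(v)+s$ is preserved by pinning, and it gives a spectral gap $\Omega(1/n)$ when $s\ge0.75\Delta$ and $\Delta$ is large. Proposition~\ref{prop:coloring} therefore also gives $O(n\log n)$ mixing for arbitrary lists of size at least $1.75\Delta$, on all graphs, for large $\Delta$.
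\end{remark}

\end{document}
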